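\documentclass{article}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\allowdisplaybreaks

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\Dh}{\widehat{\mathcal D}}
\newcommand{\Pol}{{\mathcal P}}
\newcommand{\ZZ}{{\mathcal Z}}
\newcommand{\Op}{{\rm Op}}
\newcommand{\one}{{\bf 1}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\curl}{{\rm curl}\,}
\newcommand{\dv}{{\rm div}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
\textbf{\large Localization induced by slowly decaying magnetic fields\\ without rotational symmetry}

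\vspace{0.4cm}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider a Schr\"odinger operator in the plane whose magnetic field has constant sign at infinity and decays like $|x|^{-\alpha}$, $0<\alpha<1$. For radial fields, Miller and Simon proved in 1980 that the spectrum is dense pure point. We determine which parts of this result survive without symmetry.

First, we construct a Landau index which is conserved to all orders at infinity. It follows that wave packets of positive energy spread more slowly than every power of time, and that the spectral measure is carried by a set of Hausdorff dimension zero. In particular there is no absolutely continuous spectrum.

Second, we show that the spectrum is pure point for almost every coupling of a local electric potential, but purely singular continuous in $(0,\infty)$ for a generic smooth change of the field inside a disc. The sign condition cannot be dropped: a homogeneous field with a simple zero has absolutely continuous spectrum $[0,\infty)$.
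\end{abstract}

\section{Introduction}

This paper is about the spectral type of a two dimensional Hamiltonian whose magnetic field tends to zero more slowly than $1/|x|$. Miller and Simon \cite{MS} discovered that a radial field of this kind produces eigenvalues which are dense in $[0,\infty)$, and no continuous spectrum at all; see also \cite[Section 6.2]{CFKS}. Their proof separates variables. The classical mechanism does not depend on symmetry: far from the origin, a particle turns on a circle which is small compared with the scale on which the field varies. Nevertheless, to our knowledge the quantum problem has remained open for non-radial fields. Even for a field equal to $(2+\cos\theta)|x|^{-1/2}$ at infinity, it was not known whether there is absolutely continuous spectrum.

Our starting point is the idea by which Cornean, Helffer and Purice \cite{CHP} found Landau-type spectral islands in weak, slowly varying fields. They work in a gauge covariant calculus and compare the true composition law with the one in which the field is frozen. A slowly decaying field is weak and slowly varying near infinity. We show that it has a local Landau structure there, up to errors of arbitrarily high order, and that this structure confines the particle.

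\subsection{Preliminaries}

Fix exponents $0<\alpha<\rho\le 1$. Put $\jx=(1+|x|^2)^{1/2}$ and $\|u\|_s=\|\jx^s u\|$, where $\|\cdot\|$ is the norm of $L^2(\R^2)$. The space with norm $\|\cdot\|_s$ is denoted by $L^2_s$. For $m\in\R$, let $S^m$ be the space of smooth complex functions on $\R^2$ such that
$$
|\partial^\beta f(x)|\le C_\beta\,\jx^{m-\rho|\beta|}\,,\qquad \forall\beta\in\N^2\,.
$$

\begin{hypothesis}\label{Hyp}
{\it The magnetic field $B\in S^{-\alpha}$ is real, and $|B(x)|\ge c\jx^{-\alpha}$ outside a compact set for some $c>0$. The potential $V\in S^0$ is real and tends to zero at infinity.}
\end{hypothesis}

The inequality $\alpha<\rho$ says that the cyclotron radius $\jx^\alpha$ is smaller than the length $\jx^\rho$ on which the coefficients vary. The basic example, with $\rho=1$, is a smooth field such that
\begin{equation}\label{hom}
B(r\cos\theta,r\sin\theta)=r^{-\alpha}\,\Theta(\theta)\qquad\text{for } r\ge1\,,
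\end{equation}
where $\Theta$ is smooth, periodic and has no zeros. Hypothesis \ref{Hyp} requires neither homogeneity nor any condition on the level sets of $B$.

Choose a smooth vector potential $A$ with $\curl A=B$, and set
$$
\Pi_j=-i\partial_j-A_j\,,\qquad H=\Pi_1^2+\Pi_2^2+V\,.
$$
This operator is essentially self-adjoint on $C_0^\infty(\R^2)$. Since $B$ and $V$ tend to zero, we have
\begin{equation}\label{ess}
\sigma_{\rm ess}(H)=[0,\infty)
\end{equation}
by \cite[Theorem 6.1]{CFKS} and the relative compactness of $V$.

\subsection{The main results}

\begin{theorem}\label{T1}
Assume Hypothesis \ref{Hyp}.
\begin{enumerate}
\item For every $\chi\in C_0^\infty((0,\infty))$, $s\ge0$ and $\epsilon>0$ there is $C>0$ such that
\begin{equation}\label{dyn}
\big\|\jx^s e^{-itH}\chi(H)\jx^{-s}\big\|\le C\,(1+|t|)^\epsilon\,,\qquad\forall t\in\R\,.
\end{equation}
\item The spectral measure of $H$ is carried by a set of Hausdorff dimension zero. In particular $\sigma_{\rm ac}(H)=\emptyset$.
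\end{enumerate}
\end{theorem}

The next theorem shows that both remaining spectral types occur, and that either one can be produced by an arbitrarily small local perturbation.

\begin{theorem}\label{T2}
Assume Hypothesis \ref{Hyp}.
\begin{enumerate}
\item Let $W\in C_0^\infty(\R^2)$ be non-negative and not identically zero. For Lebesgue almost every $\lambda\in\R$, the operator $H+\lambda W$ has pure point spectrum. Its eigenvalues are dense in $[0,\infty)$, and its eigenfunctions with positive eigenvalue belong to every $L^2_s$.
\item Let $D$ be an open disc on whose closure $B$ has no zeros. Let $\mathcal A$ be the Fr\'echet space of real smooth vector fields supported in $\overline D$. For all $a$ in a dense $G_\delta$ subset of $\mathcal A$, the spectrum of
$$
H_a=(\Pi_1-a_1)^2+(\Pi_2-a_2)^2+V
$$
in $(0,\infty)$ is purely singular continuous.
\end{enumerate}
\end{theorem}

Take $B$ radial and $V=0$ in the second part. We obtain smooth fields which equal a Miller--Simon field outside a disc, are arbitrarily close to it in $C^\infty$, and have no positive eigenvalue. So the literal extension of the Miller--Simon theorem to non-radial fields is false, and Theorem \ref{T1} cannot be improved to pure point spectrum.

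Our last result concerns the lower bound on $|B|$.

\begin{theorem}\label{T3}
Let $V=0$ and let $B$ be a smooth field of the form \eqref{hom}, with $0<\alpha<1$. If $\Theta$ has a simple zero, then $\sigma_{\rm ac}(H)=[0,\infty)$.
\end{theorem}

\begin{remark}
For the fields \eqref{hom} whose profile has no multiple zeros, Theorems \ref{T1} and \ref{T3} give a dichotomy. The absolutely continuous spectrum is empty if $\Theta$ has constant sign, and equals $[0,\infty)$ otherwise. The range $\alpha<1$ in Theorem \ref{T1} is optimal, by Theorem \ref{TMS} below.
\end{remark}

\begin{remark}
The potentials $V=\pm B$ are allowed. Hence the Pauli operator has no absolutely continuous spectrum under Hypothesis \ref{Hyp}. The same is true of the massless Dirac operator, whose square is the Pauli operator.
\end{remark}

\begin{remark}
For an individual non-radial field, such as an exactly homogeneous one, our theorems do not decide between point spectrum and singular continuous spectrum. We also do not treat non-radial fields with $\alpha=1$.
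\end{remark}

\subsection{Relation to earlier work}

The closest result that we know is due to C\'ardenas, Hundertmark, Stockmeyer and Vugalter \cite{CHSV}. They keep the field radial and break the symmetry by an electric potential. They bound the spreading of wave packets through the growth of the angular momentum, with rates depending on the decay of the perturbation. When the field itself is not radial at leading order, the angular momentum is far from conserved, and we replace it by a different quantity. At the critical decay $\alpha=1$, Cornean, Herbst and Skibsted \cite{CHS} studied non-radial homogeneous fields and found spiraling scattering states at high energy.

The paper \cite{CHP} locates a fixed number of spectral islands for a field with a positive mean; see \cite{CHP2} for recent developments. Here the field tends to zero, so $H$ has no gaps in $[0,\infty)$. Moreover, a state of fixed energy at distance $r$ occupies a Landau level of index about $r^\alpha$. We therefore use the frozen field comparison to construct the index itself, for all levels at once.

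Several other ingredients have known antecedents. Our Landau index is a quantum version of the magnetic moment, whose conservation to all orders in classical mechanics is part of Kruskal's theory \cite{Kr}. Its construction is a Birkhoff normal form, as used for semiclassical magnetic wells by Raymond and V\~u Ng\d{o}c \cite{RV}. Bounds of order $t^\epsilon$ were derived from normal forms, for time dependent Hamiltonians, in \cite{Ne,BGMR}. The general link between slow transport and small spectral dimension is explained in \cite{La}. The first part of Theorem \ref{T2} follows the spectral averaging strategy of \cite{SW,CH}. The second part is an analogue, for magnetic perturbations of infinite rank, of the rank one theorems of Gordon \cite{Go} and del Rio, Makarov and Simon \cite{DMS}. Theorem \ref{T3} uses Cook's method with a position space ansatz in the spirit of \cite{Ya}.

\subsection{Main steps in the proof}

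\noindent{\bf Step 1: Construction of the Landau index, see Section \ref{S-index}.}
In a constant field $b$ the operator $(\Pi_1^2+\Pi_2^2)/(2b)$ labels the Landau levels. We correct its variable field analogue to a differential operator $J$ such that the coefficients of $[H,J]$ decay as fast as we wish. To remove the obstructions, we first construct ladder operators with exact commutation relations.

\medskip

\noindent{\bf Step 2: Confinement, see Section \ref{S-conf}.}
At positive energies $J$ is comparable to $\jx^\alpha$, so its approximate conservation gives \eqref{dyn}. A counting argument then shows that, outside a set of energies of dimension zero, the resolvent maps compactly supported functions to rapidly decaying ones.

\medskip

\noindent{\bf Step 3: Local perturbations, see Section \ref{S-pert}.}
Spectral averaging avoids the exceptional energies and yields point spectrum. On the other hand, an eigenvalue which persisted under all small magnetic perturbations could be moved onto a nearby eigenvalue. We show that this forces the other eigenfunction to vanish on a disc.

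\medskip

Theorem \ref{T3} is proved in Section \ref{S-zero}. Appendix \ref{A-calc} contains the symbolic calculus, and Appendix \ref{A-facts} collects the standard estimates that we use.

\section{Previous spectral results for a radial field}

For comparison we recall the result of \cite{MS}, see also \cite[Section 6.2]{CFKS}. It is not used in our proofs.

\begin{theorem}[Miller--Simon]\label{TMS}
Let $V=0$ and $A(x)=c\,(1+|x|)^{-\alpha}(-x_2,x_1)$ with $c\ne0$ and $\alpha>0$. Then $\sigma(H)=[0,\infty)$. The spectrum is pure point if $\alpha<1$ and absolutely continuous if $\alpha>1$. If $\alpha=1$, it is pure point below $c^2$ and absolutely continuous above $c^2$.
\end{theorem}

For $\alpha<1$ the reason is that, in each sector of fixed angular momentum, the radial operator has a potential growing like $r^{2-2\alpha}$. The same proof applies to smooth versions of these fields. Without symmetry, the sectors are coupled and their eigenvalues are dense, so there is no spectral gap on which to base a perturbation argument.

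\section{The almost conserved Landau index}\label{S-index}

\subsection{Frozen symbols}

The field has constant sign outside a disc. Complex conjugation reverses this sign, so we may take it to be positive. Fix a smooth function $b>0$ which equals $B$ outside a disc. Then $b^t\in S^{-\alpha t}$ for every real $t$. We put
$$
\delta=\min\{\alpha,\rho-\alpha\}>0\,.
$$
Let $\Pol^m$ be the space of polynomials in $\xi\in\R^2$ with coefficients in $S^m$. Define
$$
\Op\Big(\sum_\beta f_\beta(x)\xi^\beta\Big)=\sum_\beta f_\beta(x)\,\Pi^\beta\,,\qquad \Pi^\beta=\Pi_1^{\beta_1}\Pi_2^{\beta_2}\,,\qquad \D^m=\Op(\Pol^m)\,.
$$
The order $m$ measures the growth of the coefficients only. The degree in $\xi$ is arbitrary.

The union of the $\D^m$ is a filtered algebra. Its completion $\Dh=\bigcup_m\Dh^m$ is described in Appendix \ref{A-calc}; there, every series whose orders tend to $-\infty$ converges. We write
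$$
X\simeq_m p\qquad\text{if}\quad p\in\Pol^m\ \text{ and }\ X-\Op(p)\in\Dh^{m-\delta}\,.
$$
Each $X\in\Dh^m$ has such a \emph{leading symbol} $p$, which is unique modulo $\Pol^{m-\delta}$. By Lemma \ref{L-calc}, if $X\simeq_m p$ and $Y\simeq_{m'}q$, then
\begin{equation}\label{rule}
XY\simeq_{m+m'}pq\,,\qquad [X,Y]\simeq_{m+m'-\alpha}\{p,q\}:=ib\,\big(\partial_{\xi_1}p\,\partial_{\xi_2}q-\partial_{\xi_2}p\,\partial_{\xi_1}q\big)\,.
\end{equation}
No derivative in $x$ appears in this bracket. It is the bracket of the constant field with value $b(x)$, and it plays the part of the frozen magnetic product of \cite{CHP}.

We shall use the variables
$$
\zeta=\frac{\xi_1+i\xi_2}{\sqrt{2b}}\,,\qquad\bar\zeta=\frac{\xi_1-i\xi_2}{\sqrt{2b}}\,,\qquad\text{in which}\qquad
\{p,q\}=\partial_\zeta p\,\partial_{\bar\zeta}q-\partial_{\bar\zeta}p\,\partial_\zeta q\,.
$$
The elements of $\Pol^m$ are exactly the finite sums $\sum c_{jl}(x)\bar\zeta^{\,j}\zeta^l$ with $c_{jl}\in S^{m-\alpha(j+l)/2}$. Thus differentiation in $\zeta$ or $\bar\zeta$ lowers the order by $\alpha/2$, and integration raises it by $\alpha/2$.

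\subsection{Ladder operators and functions of the guiding center}

\begin{lemma}\label{L-ladder}
There exist $\fa,\fa^+\in\Dh^{\alpha/2}$ with $\fa\simeq_{\alpha/2}\zeta$, $\fa^+\simeq_{\alpha/2}\bar\zeta$ and $[\fa,\fa^+]=1$.
\end{lemma}

\begin{proof}
Take $\fa^+=\Op(\bar\zeta)$ and $\fa_1=\Op(\zeta)$. By \eqref{rule}, $[\fa_1,\fa^+]-1\in\Dh^{-\delta}$. Suppose that $[\fa_k,\fa^+]-1\simeq_{-k\delta}e$. Choose $p\in\Pol^{\alpha/2-k\delta}$ with $\partial_\zeta p=-e$, and let $\fa_{k+1}=\fa_k+\Op(p)$. Since $\{p,\bar\zeta\}=-e$, we get $[\fa_{k+1},\fa^+]-1\in\Dh^{-(k+1)\delta}$. The limit of the $\fa_k$ is the required $\fa$.
\end{proof}

We never need $\fa^+$ to be the adjoint of $\fa$.

\begin{lemma}\label{L-center}
For every $f\in S^m$ there exists $\widehat f\simeq_m f$ which commutes with $\fa$ and $\fa^+$.
\end{lemma}

\begin{proof}
We construct elements $X_k\simeq_m f$ such that
$$
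U=[\fa,X_k]\quad\text{and}\quad U^+=[X_k,\fa^+]\quad\text{belong to }\Dh^{m-\alpha/2-k\delta}\,.
$$
For $k=1$ we can take $X_1=f$, because $\{\zeta,f\}=\{f,\bar\zeta\}=0$. Given $X_k$, let $u,u^+\in\Pol^{m-\alpha/2-k\delta}$ be leading symbols of $U,U^+$. As $[\fa,\fa^+]$ is a scalar, the Jacobi identity gives $[U,\fa^+]=[\fa,U^+]$. Comparing leading symbols, we find
$$
r:=\partial_{\bar\zeta}u^+-\partial_\zeta u\in\Pol^{m-\alpha-(k+1)\delta}\,.
$$
Define
$$
p(x,\xi)=\int_0^1\big(\bar\zeta\,u(x,t\xi)+\zeta\,u^+(x,t\xi)\big)\,dt\ \in\Pol^{m-k\delta}\,.
$$
Differentiating under the integral sign, we obtain
$$
\partial_{\bar\zeta}p-u=\zeta\int_0^1t\,r(x,t\xi)\,dt\,,\qquad
\partial_\zeta p-u^+=-\bar\zeta\int_0^1t\,r(x,t\xi)\,dt\,.
$$
Both differences lie in $\Pol^{m-\alpha/2-(k+1)\delta}$. Since $\{\zeta,p\}=\partial_{\bar\zeta}p$ and $\{p,\bar\zeta\}=\partial_\zeta p$, the element $X_{k+1}=X_k-\Op(p)$ has the property required at step $k+1$. We take $\widehat f=\lim X_k$.
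\end{proof}

\subsection{The normal form}

\begin{proposition}\label{P-J}
For every $M\ge0$ there is a differential operator $J\in\D^\alpha$ such that
$$
J\simeq_\alpha\frac{|\xi|^2}{2b}\qquad\text{and}\qquad[H,J]\in\D^{-M}\,.
$$
\end{proposition}

\begin{proof}
Let $\mathcal N=\fa^+\fa\simeq_\alpha|\zeta|^2$, and let $\mathcal C$ be the commutant of $\mathcal N$ in $\Dh$. Every rotation invariant symbol $\sum_jc_j|\zeta|^{2j}\in\Pol^m$ is the leading symbol of an element of $\mathcal C\cap\Dh^m$, namely of $\sum_j\widehat{c_j}\,\mathcal N^j$.

We claim that for every $k\ge1$ there is an automorphism $\Phi_k$ of $\Dh$ such that $\Phi_k^{\pm1}-{\rm id}$ maps each $\Dh^m$ into $\Dh^{m-\delta}$, and
\begin{equation}\label{nf}
\Phi_k(H)=C_k+Y_k\,,\qquad C_k\in\mathcal C\,,\quad Y_k\in\Dh^{-k\delta}\,.
\end{equation}
We have $H\simeq_0 h:=2b|\zeta|^2+V$, and $h$ is rotation invariant. So $\Phi_1={\rm id}$ works.

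Assume \eqref{nf}, and let $\sum c_{jl}\bar\zeta^{\,j}\zeta^l\in\Pol^{-k\delta}$ be a leading symbol of $Y_k$. Put
$$
p=\sum_{j\ne l}\frac{c_{jl}}{2b\,(j-l)}\,\bar\zeta^{\,j}\zeta^l\in\Pol^{\alpha-k\delta}\,.
$$
By \eqref{rule}, the derivation $L=[\Op(p),\cdot\,]$ lowers orders by $k\delta$. Hence the series $e^{\pm L}$ converge and define mutually inverse automorphisms of $\Dh$. Now $\{|\zeta|^2,\bar\zeta^{\,j}\zeta^l\}=(j-l)\bar\zeta^{\,j}\zeta^l$ and $\Phi_k(H)\simeq_0h$, so that
$$
L\,\Phi_k(H)\simeq_{-k\delta}\{p,h\}=-\sum_{j\ne l}c_{jl}\,\bar\zeta^{\,j}\zeta^l\,.
$$
The terms $L^n\Phi_k(H)$ with $n\ge2$ belong to $\Dh^{-2k\delta}\subset\Dh^{-(k+1)\delta}$. Therefore
$$
e^L\Phi_k(H)-C_k\simeq_{-k\delta}\sum_jc_{jj}|\zeta|^{2j}\,.
$$
The right hand side is the leading symbol of an element of $\mathcal C$, which we add to $C_k$. This proves \eqref{nf} for $\Phi_{k+1}=e^L\Phi_k$.

Choose $k$ with $k\delta\ge M$, and set $\widetilde J=\Phi_k^{-1}(\mathcal N)$. Then $\widetilde J\simeq_\alpha|\zeta|^2$, and
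$$
[H,\widetilde J\,]=\Phi_k^{-1}\big([Y_k,\mathcal N]\big)\in\Dh^{-M}\,.
$$
Any $J\in\D^\alpha$ with $J-\widetilde J\in\Dh^{-M}$ has the stated properties.
\end{proof}

\section{Confinement and spectral analysis}\label{S-conf}

\subsection{Proof of the propagation estimate}

Fix $\chi\in C_0^\infty((0,\infty))$ and a compact interval $I\subset(0,\infty)$ containing its support. Let $n\ge1$ be an integer and put $s=n\alpha$. Take $J$ from Proposition \ref{P-J} with $M=s$, and let $K=(2J)^n$. Then
\begin{equation}\label{K}
K\in\D^s\,,\qquad[H,K]\in\D^0\,,\qquad K=b^{-n}H^n+\sum_\beta f_\beta\Pi^\beta\,,
\end{equation}
where the sum is finite and $f_\beta=o(\jx^s)$ at infinity. Indeed, $K$ and $b^{-n}H^n$ have the leading symbols $b^{-n}|\xi|^{2n}$ and $b^{-n}(|\xi|^2+V)^n$, and $V$ tends to zero.

\begin{lemma}\label{L-coer}
If $u\in L^2_s$ belongs to the range of $\one_I(H)$, then
$$
\|Ku\|\le C\|u\|_s\,,\qquad\|[H,K]u\|\le C\|u\|\,,\qquad\|u\|_s\le C\big(\|Ku\|+\|u\|\big)\,.
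$$
\end{lemma}

\begin{proof}
Choose $\widetilde\chi\in C_0^\infty((0,\infty))$ equal to $1$ on $I$. Since $u=\widetilde\chi(H)u$, Lemma \ref{L-weight} gives $\|\Pi^\beta u\|_s\le C_\beta\|u\|_s$ and $\|\Pi^\beta u\|\le C_\beta\|u\|$. This proves the first two bounds. Applied to the function $\lambda^{-n}\widetilde\chi(\lambda)$, the same lemma gives
$$
\|u\|_s\le C\|H^nu\|_s\le C\|b^{-n}H^nu\|\le C\|Ku\|+C\sum_\beta\|f_\beta\Pi^\beta u\|\,.
$$
For every $\eta>0$ we have $|f_\beta|\le\eta\jx^s+C_\eta$. So the last sum is at most $C\eta\|u\|_s+C'_\eta\|u\|$, and we conclude by taking $\eta$ small.
\end{proof}

Let $v\in C_0^\infty(\R^2)$ and $u(t)=e^{-itH}\chi(H)v$. By Lemma \ref{L-weight}, the map $t\mapsto\Pi^\beta u(t)$ is smooth with values in every weighted space. In particular $Ku(t)$ is in the domain of $H$, and
$$
i\partial_t\,Ku=H\,Ku-[H,K]u\,.
$$
Duhamel's formula and Lemma \ref{L-coer} yield $\|Ku(t)\|\le C\|v\|_s+C|t|\,\|v\|$, and then
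$$
\|u(t)\|_s\le C(1+|t|)\,\|v\|_s\,.
$$
Thus $e^{-itH}\chi(H)$ has norm $O(1+|t|)$ on $L^2_{n\alpha}$ and norm $O(1)$ on $L^2$. By interpolation, its norm on $L^2_{s'}$ is $O\big((1+|t|)^{s'/(n\alpha)}\big)$ for $0\le s'\le n\alpha$. Since $n$ is arbitrary, \eqref{dyn} follows. \qed

\medskip

We record a consequence. For $F\in C_0^\infty(\R)$, $s\ge0$, $E\in\R$ and $0<\eta\le1$, Fourier inversion and \eqref{dyn} with $\epsilon=1$ give
\begin{equation}\label{window}
\Big\|F\Big(\frac{H-E}{\eta}\Big)\chi(H)v\Big\|_s\le C\eta^{-1}\|v\|_s\,,
\end{equation}
with $C$ independent of $E$, $\eta$ and $v$.

\subsection{The exceptional energies}

\begin{proposition}\label{P-Z}
There is a Borel set $\ZZ\subset(0,\infty)$ of Hausdorff dimension zero with the following property. For every $E\in(0,\infty)\setminus\ZZ$, every disc $D$ and every $N\in\N$,
\begin{equation}\label{thin}
\big\|\one_{[E-\eta,E+\eta]}(H)\,\one_D\big\|=O(\eta^N)\qquad\text{as }\eta\to0\,.
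\end{equation}
\end{proposition}

\begin{proof}
By taking a countable union, it is enough to treat a fixed disc $D$, a fixed $N$, and energies in a fixed compact interval $I\subset(0,\infty)$. Choose $\chi\in C_0^\infty((0,\infty))$ equal to $1$ near $I$, and $F\in C_0^\infty((-3,3))$ equal to $1$ on $[-2,2]$. For $0<\eta\le1$ and $j\in\Z$ put
$$
T_j=F(\eta^{-1}H-j)\,\chi(H)\,\one_D\,.
$$
We call $j$ \emph{resonant} at scale $\eta$ if $\|T_j\|>\eta^N$.

Fix $s>0$. For each resonant $j$, choose a unit vector $v_j$ with $\|T_jv_j\|>\eta^N$, and let $w_j=T_jv_j/\|T_jv_j\|$. By \eqref{window} we have $\|w_j\|_s\le C_s\eta^{-N-1}$. Hence
$$
\|\one_{\{|x|\le R\}}w_j\|^2\ge\tfrac34\,,\qquad\text{where } R=\big(2C_s\eta^{-N-1}\big)^{1/s}\,.
$$
The $w_j$ belong to the range of $\one_{{\rm supp}\,\chi}(H)$. Those with $j$ in a fixed residue class modulo $6$ are orthonormal, because their spectral supports are disjoint. By the trace bound \eqref{trace}, the number of resonant $j$ is therefore at most
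$$
CR^2=C'_s\,\eta^{-2(N+1)/s}\,.
$$
The definition of resonance does not involve $s$. So this number is $O(\eta^\kappa{}^{\,\cdot(-1)})$, that is $O(\eta^{-\kappa})$, for every $\kappa>0$.

Consider the set of those $E\in I$ for which there are infinitely many dyadic scales $\eta=2^{-n}$ with a resonant $j$ such that $|E-j\eta|\le\eta$. It is a Borel set, and the preceding count shows that its Hausdorff dimension is zero. Let $E\in I$ lie outside this set, and let $\eta$ be a small dyadic number. The integer $j$ nearest to $E/\eta$ is not resonant, and $F(\eta^{-1}\lambda-j)\chi(\lambda)=1$ for $|\lambda-E|\le\eta$. This gives \eqref{thin} for dyadic $\eta$, and then for all $\eta$ by monotonicity.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{T1}]
Let $\mu$ be the spectral measure of a compactly supported vector. By \eqref{thin}, the set $(0,\infty)\setminus\ZZ$ is covered by the sets
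$$
G_n=\big\{E\in(0,n]:\ \mu([E-\eta,E+\eta])\le\eta^2\ \text{ for all }0<\eta<1/n\big\}\,.
$$
Each $G_n$ can be covered by $O(\eta^{-1})$ intervals $[E-\eta,E+\eta]$ with $E\in G_n$, so it is $\mu$-null. Compactly supported vectors are dense, hence $\one_{(0,\infty)\setminus\ZZ}(H)=0$. By \eqref{ess}, the spectrum in $(-\infty,0]$ is countable.
\end{proof}

\subsection{The resolvent at a non-exceptional energy}

\begin{lemma}\label{L-res}
Let $E\in(0,\infty)\setminus\ZZ$ and $f\in C_0^\infty(\R^2)$. There is a solution $g=R_Ef$ of $(H-E)g=f$ such that $\Pi^\beta g\in L^2_s$ for all $\beta$ and $s$. If $u\in L^2_{-2}$ solves $(H-E)u=f$ in the sense of distributions, then $u=R_Ef$.
\end{lemma}

\begin{proof}
Choose $\psi\in C_0^\infty((-1,1))$ equal to $1$ near $0$. Put $\psi_n(\lambda)=\psi(2^n(\lambda-E))$, and fix $n_0$ with $2^{-n_0}<E/2$. Define
$$
F_*(\lambda)=\frac{1-\psi_{n_0}(\lambda)}{\lambda-E}\,,\qquad
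F_n(\lambda)=\frac{\psi_n(\lambda)-\psi_{n+1}(\lambda)}{\lambda-E}\quad(n\ge n_0)\,.
$$
By Lemma \ref{L-weight}, $F_*(H)f$ is in every $L^2_s$. We have $F_n(\lambda)=2^nF(2^n(\lambda-E))$ for a fixed $F\in C_0^\infty((-1,1))$. Hence \eqref{thin} and \eqref{window} give, for all $N$ and $s$,
$$
\|F_n(H)f\|\le C_N2^{-nN}\,,\qquad\|F_n(H)f\|_{2s}\le C_s4^n\,.
$$
Since $\|v\|_s^2\le\|v\|\,\|v\|_{2s}$, the series $g=F_*(H)f+\sum_{n\ge n_0}F_n(H)f$ converges in every $L^2_s$. Moreover $\psi_n(H)f\to0$, so $(H-E)g=f$. The bounds on $\Pi^\beta g$ follow from \eqref{elliptic}.

For the last assertion, let $w=u-g\in L^2_{-2}$, so that $(H-E)w=0$. Given $f'\in C_0^\infty$, test this equation against $\vartheta(x/R)R_Ef'$, where $\vartheta\in C_0^\infty$ equals $1$ near the origin. The decay of $R_Ef'$ and of $\Pi_jR_Ef'$ lets us pass to the limit $R\to\infty$. We obtain $\langle f',w\rangle=0$, hence $w=0$.
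\end{proof}

\section{Local perturbations}\label{S-pert}

\subsection{Point spectrum for almost every coupling}

We prove the first part of Theorem \ref{T2}. Let $\ZZ$ be the set associated with $H$ in Proposition \ref{P-Z}, and let $H^\lambda=H+\lambda W$. Since $\ZZ$ is Lebesgue null, spectral averaging (fact (F3) in Appendix \ref{A-facts}) gives
\begin{equation}\label{avg}
W^{1/2}\,\one_\ZZ(H^\lambda)\,W^{1/2}=0
\end{equation}
for almost every $\lambda$. Fix such a $\lambda$, and let $\int P(E)\,d\mu(E)$ be the eigenfunction expansion (F2) of $H^\lambda$.

By \eqref{avg} and the positivity of $P(E)$, we have $W^{1/2}P(E)=0$ for $\mu$-almost every $E\in\ZZ$. The range of $P(E)$ consists of solutions of $(H^\lambda-E)u=0$. By unique continuation (F1), none of them except $0$ vanishes on $\{W>0\}$. As $P(E)\ne0$ almost everywhere, we conclude that $\mu(\ZZ)=0$.

Thus, for $\mu$-almost every $E>0$, we have $E\notin\ZZ$ and there is a non-zero $u\in L^2_{-2}$ with $(H-E)u=-\lambda Wu$. This $u$ is smooth by elliptic regularity. Lemma \ref{L-res} shows that $u=-\lambda R_E(Wu)$ belongs to every $L^2_s$, so $E$ is an eigenvalue of $H^\lambda$. There are only countably many eigenvalues, hence the spectrum is pure point. The eigenvalues are dense in $[0,\infty)$ by \eqref{ess}.

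Finally, no eigenvalue of $H^\lambda$ lies in the $\mu$-null set $\ZZ$. So Lemma \ref{L-res} applies to every eigenfunction with positive eigenvalue. \qed

\subsection{Generic absence of eigenvalues}

We prove the second part of Theorem \ref{T2}. For $a\in\mathcal A$, the operator $H_a$ satisfies Hypothesis \ref{Hyp}. By Theorem \ref{T1}, it is therefore enough to exclude positive eigenvalues.

We denote Sobolev spaces by $\mathcal H^k$. For $k\ge4$, let $\mathcal A_k$ be the closure of $\mathcal A$ in $\mathcal H^k$; its elements are of class $C^2$. The operators $H_a$, $a\in\mathcal A_4$, have a common domain and depend continuously on $a$ in the norm resolvent sense. For a unit vector $\varphi$ and a compact interval $I\subset(0,\infty)$, put
$$
\mathcal F(\varphi,I)=\Big\{a\in\mathcal A_4:\ \|\one_{\{E\}}(H_a)\varphi\|^2\ge\tfrac9{10}\ \text{ for some }E\in I\Big\}\,.
$$
This set is closed, because the spectral measure of $\varphi$ depends weakly continuously on $a$. Countably many such sets cover all $a$ for which $H_a$ has a positive eigenvalue. By Baire's theorem, it suffices to show that $\mathcal F(\varphi,I)\cap\mathcal A$ has empty interior in $\mathcal A$.

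Suppose that this fails. Then, for some $k\ge4$, the set $\mathcal F(\varphi,I)$ contains an open ball $\mathcal U$ of the Banach space $\mathcal A_k$.

\medskip

\noindent{\bf Step 1: The persistent eigenfunction.}
For $a\in\mathcal U$, the energy $E=E_a$ in the definition of $\mathcal F(\varphi,I)$ is unique. Let $u_a$ be the normalization of $\one_{\{E_a\}}(H_a)\varphi$. For $a,a'\in\mathcal U$ we have ${\rm Re}\,\langle u_{a'},u_a\rangle\ge\frac9{10}-\frac1{10}$, and
\begin{equation}\label{FH}
(E_a-E_{a'})\,\langle u_{a'},u_a\rangle=\langle u_{a'},(H_a-H_{a'})u_a\rangle\,.
\end{equation}
The norms $\|\Pi_ju_a\|$ are bounded on $\mathcal U$, so $a\mapsto E_a$ is Lipschitz. Consequently
$$
\one_{\{E_a\}}(H_a)\varphi=\lim_{n\to\infty}\big(1+n^2(H_a-E_a)^2\big)^{-1}\varphi
$$
is a pointwise limit of continuous functions of $a$. Such a limit has a point of continuity $a^\circ\in\mathcal U$. We put $u=u_{a^\circ}$.

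By elliptic regularity, the $u_a$ are bounded in $\mathcal H^{k+1}(D)$. Interpolating, we find that $u_a\to u$ in $\mathcal H^k(D)$, as well as in $L^2(\R^2)$, when $a\to a^\circ$.

The continuous field $B^\circ=B+\curl a^\circ$ equals $B$ on $\partial D$, so it has no zeros on some open subset of $D$. By (F1), $u$ does not vanish identically on that subset. We can thus choose a disc $D'\subset D$ on whose closure neither $u$ nor $B^\circ$ has a zero.

\medskip

\noindent{\bf Step 2: Magnetic perturbations reach every direction.}
For complex vector fields $z$ define
$$
Tz=2\,z\cdot(\Pi-a^\circ)u-i(\dv z)\,u\,.
$$
We claim that $T:\mathcal H_0^k(D')^2\to\mathcal H_0^{k-1}(D')$ is onto. Write
$$
Tz=u\,(L_1z_1+L_2z_2)\,,\qquad L_j=-i\partial_j+2\gamma_j\,,\qquad\gamma=u^{-1}(\Pi-a^\circ)u\in\mathcal H^k(D')^2\,.
$$
Multiplication by $u$, or by $B^\circ$, is an isomorphism of $\mathcal H_0^{k-1}(D')$. By (F4), the divergence has closed range of codimension one. The map $z\mapsto\gamma\cdot z$ is compact, so $T$ has closed range. Next, $\curl\gamma=-B^\circ$ gives $[L_1,L_2]=2iB^\circ$. For $f\in C_0^\infty(D')$ we therefore have
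$$
T(L_2f,-L_1f)=2i\,uB^\circ f\,.
$$
Hence the range is also dense, which proves the claim.

For $w\in L^2(\R^2)$ set
$$
m(w)=\sup\big\{|\langle w,f\rangle|:\ f\in\mathcal H_0^{k-1}(D'),\ \|f\|_{\mathcal H^{k-1}}\le1\big\}\,.
$$
Let $\mathcal B$ be the set of \emph{real} vector fields in the unit ball of $\mathcal H_0^k(D')^2$. The open mapping theorem gives
\begin{equation}\label{open}
m(w)\le C\sup_{z\in\mathcal B}|\langle w,Tz\rangle|\,.
\end{equation}
For real $z$ the number $\langle u,Tz\rangle$ is real. By \eqref{open} it is not always zero, so we can fix a real $z_0\in\mathcal H_0^k(D')^2$ with $\langle u,Tz_0\rangle=-1$. We also fix a non-negative $W\in C_0^\infty(D')$, $W\not\equiv0$, and put $\Lambda=3+\sup_{z\in\mathcal B}|\langle u,Tz\rangle|$.

\medskip

\noindent{\bf Step 3: Tuning a resonance.}
Let $\epsilon>0$ be small. The constants in the $O$-terms below depend only on the objects already fixed. Choose a ball $\mathcal U_\epsilon\subset\mathcal U$ about $a^\circ$, of diameter at most $\epsilon$, on which
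$$
\|u_a-u\|+\|u_a-u\|_{\mathcal H^k(D)}\le\epsilon\,.
$$
Choose a smooth $a^*\in\mathcal U_\epsilon\cap\mathcal A$. Then fix $t>0$ so small that
$$
a=a^*+tz+\tau z_0\in\mathcal U_\epsilon\qquad\text{for all }z\in\mathcal B\text{ and }|\tau|\le\Lambda t\,.
$$
With $y=a-a^*$ we have
$$
H_a-H_{a^*}=-2y\cdot(\Pi-a^*)+i\,\dv y+|y|^2\,.
$$
Since $\mathcal H^{k-1}(D')$ is an algebra, it follows that
\begin{equation}\label{lin}
(H_a-H_{a^*})u_a=-t\,Tz-\tau\,Tz_0+O(\epsilon t)\qquad\text{in }\mathcal H_0^{k-1}(D')\,.
\end{equation}
Inserting this in \eqref{FH}, we get
\begin{equation}\label{move}
E_a-E_{a^*}=\tau-t\,\langle u,Tz\rangle+O(\epsilon t)\,.
\end{equation}

Apply the first part of Theorem \ref{T2} to $H_{a^*}$. There is a $\lambda$ with $|\lambda|\le\epsilon t$ such that $H_{a^*}+\lambda W$ has an eigenvalue $e\in(E_{a^*}+t,\,E_{a^*}+2t)$. Let $w\ne0$ be a corresponding eigenfunction.

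By \eqref{move} and the intermediate value theorem, for each $z\in\mathcal B$ there is a $\tau$ with $|\tau|\le\Lambda t$ and $E_a=e$. When $z=0$, this $\tau$ is at least $t/2$. For these choices of $a$, \eqref{lin} gives
\begin{align*}
0=\langle w,(H_a-e)u_a\rangle&=\langle w,(H_a-H_{a^*}-\lambda W)u_a\rangle\\
&=-t\,\langle w,Tz\rangle-\tau\,\langle w,Tz_0\rangle+O(\epsilon t)\,m(w)\,.
\end{align*}
The case $z=0$ shows that $\langle w,Tz_0\rangle=O(\epsilon)\,m(w)$. The general case then shows that $\langle w,Tz\rangle=O(\epsilon)\,m(w)$, uniformly in $z\in\mathcal B$. By \eqref{open}, $m(w)\le C\epsilon\,m(w)$.

For small $\epsilon$ this forces $m(w)=0$. Then $w$ vanishes on $D'$, which contradicts (F1). \qed

\section{Fields with a line of zeros}\label{S-zero}

We prove Theorem \ref{T3} by constructing states which escape along a ray where the field vanishes. In this section the coordinates are denoted by $(x,y)$.

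After a rotation, and a complex conjugation if necessary, we have $\Theta(0)=0$ and $\kappa:=\Theta'(0)>0$. For $x\ge1$,
$$
B(x,y)=x^{-\alpha}g(y/x)\,,\qquad g(\tau)=(1+\tau^2)^{-\alpha/2}\,\Theta(\arctan\tau)\,.
$$
Here $g(0)=0$, $g'(0)=\kappa$, and $g',g''$ are bounded. We use the gauge $A_2=0$, $A_1=-\int_0^yB(x,y')\,dy'$, and put
$$
\nu=\frac{1+\alpha}2\in\Big(\frac12,1\Big)\,.
$$
For $x\ge1$ and all $y$, Taylor's formula gives
\begin{equation}\label{A1}
|A_1|+x|\partial_xA_1|\le Cy^2x^{-2\nu}\,,\qquad
\Big|A_1+\frac\kappa2\,y^2x^{-2\nu}\Big|\le C|y|^3x^{-1-2\nu}\,.
\end{equation}

For $f\in C_0^\infty((0,\infty))$, $k>0$ and large $t$, define
\begin{gather*}
\omega=(\kappa k)^{1/2}(2kt)^{-\nu}\,,\qquad
F(t,k,y)=f(k)\,t^{-\nu/4}\exp\Big(-\frac{it\omega}{1-\nu}-\Big(\omega-\frac{i\nu}{4t}\Big)\frac{y^2}2\Big)\,,\\
\psi_f(t,x,y)=t^{-1/2}e^{ix^2/4t}\,F\Big(t,\frac x{2t},y\Big)\,.
\end{gather*}
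The function $\psi_f(t)$ is supported in $\{x\ge1\}$ and belongs to the domain of $H$. Its norm does not depend on $t$:
$$
\|\psi_f(t)\|^2=\int_0^\infty|f(k)|^2\,d\varrho(k)\,,\qquad d\varrho(k)=2\sqrt\pi\,(\kappa k)^{-1/4}(2k)^{\nu/2}\,dk\,.
$$
The Gaussian has width of order $t^{\nu/2}$, and its phase has size $t^{1-\nu}$. Hence
\begin{equation}\label{gauss}
\|y^j\partial_k^lF(t)\|_{L^2(dk\,dy)}\le C_{jl}\,t^{j\nu/2+l(1-\nu)}\,.
\end{equation}
A direct calculation gives
$$
(i\partial_t+\partial_y^2-\omega^2y^2)F=\Big(\frac\nu8-\frac{\nu^2}{16}\Big)\frac{y^2}{t^2}\,F\,.
$$
Therefore $(i\partial_t-H)\psi_f=t^{-1/2}e^{ix^2/4t}\,G$, where, with $x=2kt$,
$$
G=\Big(\frac\nu8-\frac{\nu^2}{16}\Big)\frac{y^2}{t^2}F+\frac{\partial_k^2F}{4t^2}+\big(2kA_1+\omega^2y^2\big)F-\frac it\,A_1\partial_kF-i(\partial_xA_1)F-A_1^2F\,.
$$
By \eqref{A1} and \eqref{gauss}, the norms of these six terms are bounded by constants times
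$$
t^{\nu-2}\,,\quad t^{-2\nu}\,,\quad t^{-1-\nu/2}\,,\quad t^{-2\nu}\,,\quad t^{-1-\nu}\,,\quad t^{-2\nu}\,,
$$
respectively. All of them are integrable at infinity. So the limit
$$
\Omega f=\lim_{t\to\infty}e^{itH}\psi_f(t)
$$
exists, and $\Omega$ extends to an isometry from $L^2(d\varrho)$ into $L^2(\R^2)$.

The operator $-i\partial_x$ acts on $F$ as $k-\frac i{2t}\partial_k$, and $\|\partial_y^2F(t)\|=O(t^{-\nu})$. Together with \eqref{A1} and \eqref{gauss}, this gives
$$
\|H\psi_f(t)-\psi_{k^2f}(t)\|=O(t^{-\nu})\,.
$$
Since $H$ is closed, $H\Omega f=\Omega(k^2f)$. Applying this to $(k^2-z)^{-1}f$ for non-real $z$, we obtain $(H-z)^{-1}\Omega=\Omega\,(k^2-z)^{-1}$. The range of $\Omega$ thus reduces $H$, and on it $H$ is unitarily equivalent to multiplication by $k^2$. As $H\ge0$, the theorem follows. \qed

\appendix
\section*{Appendices}

\section{The gauge covariant calculus with decaying coefficients}\label{A-calc}

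The map $\Op$ is injective, as one sees by looking at the terms of highest degree. The calculus rests on the two relations
\begin{equation}\label{ccr}
[\Pi_j,f]=-i\partial_jf\,,\qquad[\Pi_1,\Pi_2]=iB\,,
\end{equation}
in which the vector potential does not appear.

\begin{lemma}\label{L-calc}
If $p\in\Pol^m$ and $q\in\Pol^{m'}$, then
$$
\Op(p)\,\Op(q)-\Op\big(pq-ib\,\partial_{\xi_2}p\,\partial_{\xi_1}q\big)\in\D^{m+m'-\alpha-\delta}\,.
$$
In particular $\D^m\D^{m'}\subset\D^{m+m'}$ and $[\D^m,\D^{m'}]\subset\D^{m+m'-\alpha}$.
\end{lemma}

\begin{proof}
It is enough to consider $p=f\xi^\beta$ and $q=g\xi^\gamma$. We bring $f\Pi^\beta g\Pi^\gamma$ to ordered form by repeated use of \eqref{ccr}. Every commutator removes at least one factor $\Pi_j$, so the process terminates. A commutator of the first kind lowers the order by $\rho$, and one of the second kind lowers it by $\alpha$.

Since $\alpha+\delta=\min\{\rho,2\alpha\}$, only two types of terms survive modulo $\D^{m+m'-\alpha-\delta}$. The first is the term without commutators, $fg\,\Pi^{\beta+\gamma}$. The second type has exactly one commutator, coming from an exchange $\Pi_2\Pi_1=\Pi_1\Pi_2-iB$. There are $\beta_2\gamma_1$ such exchanges, and their total contribution is
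$$
-i\,\beta_2\gamma_1\,Bfg\,\Pi^{\beta+\gamma-(1,1)}\,.
$$
Finally $B-b$ has compact support, so it belongs to every $S^m$.
\end{proof}

Let $\D=\bigcup_m\D^m$. We define $\Dh$ as the projective limit of the vector spaces $\D/\D^{-M}$ for $M\to\infty$, and $\Dh^m$ as the projective limit of the $\D^m/\D^{-M}$. Each element of $\Dh^m$ is a formal series $\sum_jP_j$ with $P_j\in\D^{m_j}$, $m_j\le m$ and $m_j\to-\infty$. An operator in $\D$ has its image in $\Dh^m$ exactly when it belongs to $\D^m$.

By Lemma \ref{L-calc} the product extends to $\Dh$, with the same inclusions for products and commutators. The same lemma and the inequality $\delta\le\alpha$ give \eqref{rule}.

\section{Weighted estimates and quoted results}\label{A-facts}

Throughout this appendix, $H$ satisfies Hypothesis \ref{Hyp}.

\begin{lemma}\label{L-weight}
Let $s\in\R$.
\begin{enumerate}
\item If $|F^{(n)}(\lambda)|\le C_n(1+|\lambda|)^{-1-n}$ for all $n$, then $F(H)$ is bounded on $L^2_s$. Its norm is controlled by finitely many of the $C_n$.
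\item If $|\beta|\le2n$, then for smooth $u$
\begin{equation}\label{elliptic}
\|\Pi^\beta u\|_s\le C\big(\|H^nu\|_s+\|u\|_s\big)\,.
\end{equation}
\item If $F\in C_0^\infty(\R)$, then $\Pi^\beta F(H)$ is bounded on $L^2_s$ for every $\beta$, and depends continuously on $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D_x$ be the unit disc centered at $x$. The kernel estimate of Germinet and Klein \cite{GK}, which covers magnetic Schr\"odinger operators, states that for every $N$ there is $n_N$ such that
$$
\|\one_{D_x}F(H)\one_{D_y}\|\le C_N\,(1+|x-y|)^{-N}\sum_{n\le n_N}\int_\R|F^{(n)}(\lambda)|\,(1+|\lambda|)^{n-1}\,d\lambda\,.
$$
The first assertion follows by the Schur test.

For the second, use the transverse gauge centered at $x$ on the disc of radius $2$ about $x$. In this gauge the vector potential and all its derivatives are bounded uniformly in $x$. The interior elliptic estimate for $H^n$ then bounds $\|\Pi^\beta u\|_{L^2(D_x)}$ by the $L^2$ norms of $H^nu$ and $u$ on the larger disc, with a constant independent of $x$. These three norms are gauge invariant. Squaring and integrating against $\jx^{2s}\,dx$ gives \eqref{elliptic}.

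The third assertion follows from the first two, applied to $F(\lambda)$ and $\lambda^nF(\lambda)$.
\end{proof}

By the diamagnetic inequality \cite[Chapter 1]{CFKS} and the boundedness of $V$, the kernel of $e^{-H}$ is dominated by a multiple of the free heat kernel. Hence, for bounded Borel sets $\Delta\subset\R$ and $f\in L^2(\R^2)$,
\begin{equation}\label{trace}
{\rm Tr}\,\big(\bar f\,\one_\Delta(H)\,f\big)\le C_\Delta\|f\|^2\,.
\end{equation}

We also use the following published results.

\medskip

\noindent{\bf (F1) Unique continuation} \cite[Section 17.2]{Ho}. Let $u\in\mathcal H^2_{\rm loc}(\R^2)$ satisfy $|\Delta u|\le C_K(|u|+|\nabla u|)$ on every compact set $K$. If $u$ vanishes on a non-empty open set, then $u=0$.

\medskip

\noindent{\bf (F2) Eigenfunction expansion} \cite{PSW,KKS}. The measure $\mu(\Delta)={\rm Tr}\,\big(\jx^{-2}\one_\Delta(H)\jx^{-2}\big)$ is locally finite by \eqref{trace}, and has the same null sets as the spectral measure of $H$. For $\mu$-almost every $E$ there is a non-zero positive operator $P(E):L^2_2\to L^2_{-2}$ whose range consists of distributional solutions of $(H-E)u=0$. For bounded Borel sets $\Delta$ one has $\one_\Delta(H)=\int_\Delta P(E)\,d\mu(E)$, as operators from $L^2_2$ to $L^2_{-2}$.

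\medskip

\noindent{\bf (F3) Spectral averaging} \cite[Section 4]{CH}. Let $W\ge0$ be bounded, and let $\Delta$ be a Borel set of Lebesgue measure zero. Then $W^{1/2}\one_\Delta(H+\lambda W)W^{1/2}=0$ for almost every $\lambda$.

\medskip

\noindent{\bf (F4) Bogovski\u{\i}'s theorem} \cite[Section III.3]{Ga}. For a disc $D'$ and an integer $k\ge1$, the divergence maps $\mathcal H_0^k(D')^2$ onto the space of functions in $\mathcal H_0^{k-1}(D')$ with integral zero.

\end{document}
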